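\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teor}{Theorem}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lem}[teor]{Lemma}
\newtheorem{cor}[teor]{Corollary}
\newtheorem{Definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\hZ}{\widehat{Z}}
\newcommand{\te}{\theta}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\re}{Re}


\begin{document}

\title[Topological rigidity of gluing]{Topological rigidity of gluing for the Einstein constraint equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

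\begin{abstract}
We prove that, under the dominant energy condition, connected sums are the only orientable changes of topology which a three-dimensional initial data set can undergo inside a region of small volume and small boundary area. The metric is only required to stay $C^0$-close to the original one outside the region, and nothing but the energy condition is assumed inside. In particular, we obtain a topological stability theorem for scalar curvature bounded from below. We then show that, on spin manifolds of any dimension, gluing along a set of zero codimension one measure cannot make a contractible loop essential.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

An initial data set is a triple $(M,g,\Pi)$, where $(M,g)$ is a smooth Riemannian manifold of dimension $m\geq 3$ and $\Pi$ is a smooth symmetric $2$-tensor. Its constraint quantities are
\begin{eqnarray*}
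J(g,\Pi) & := & \dv_g\Pi-d(\tr_g\Pi)\,,\\
\rho(g,\Pi) & := & R_g-|\Pi|_g^2+(\tr_g\Pi)^2\,.
\end{eqnarray*}
The data solve the vacuum constraint equations if $\rho$ and $J$ vanish, and they satisfy the dominant energy condition if $\rho\geq 2|J|$.

A gluing theorem changes the topology of a solution inside a small region while leaving it almost untouched elsewhere. Isenberg, Mazzeo and Pollack \cite{IMP} glued vacuum data at points, and Chru\'sciel, Isenberg and Pollack \cite{CIP} localized their construction. Mazzieri \cite{Mazz} and Delay and Mazzieri \cite{DM} glued along submanifolds of codimension at least three, in analogy with the surgery theorem for positive scalar curvature \cite{GL}. When $m=3$, all of these constructions produce connected sums, a wormhole being a sum with $S^2\times S^1$.

The problem posed in the introduction of \cite{IMP} is more general: can a given surgery be performed on a geometrically small set, with new data close to the old ones away from it? Dehn surgery is named there as the other basic possibility in dimension three. Any two closed orientable $3$-manifolds differ by Dehn surgery on a link, so a gluing theorem along curves would approximate a given solution by solutions of arbitrary topology. The purpose of this paper is to show that there is no such theorem, and to determine the topologies which do occur.

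\subsection{Gluing in dimension three}

We begin with a definition which does not refer to any particular method of gluing. Fix a Riemannian manifold $(M,g)$ without boundary, not necessarily complete, a compact set $X\subset M$ and a constant $A>0$. If $M$ is closed one may take $X=M$.

\begin{Definition}[Modification]\label{def}
An initial data set $(M',g',\Pi')$ is a $\delta$-modification of $(M,g)$ if
$$
M' \,=\, (M\setminus \inte Z)\,\cup_{\partial Z}\, Z'\,,
$$
where $Z\subset X$ is a compact smooth domain, $Z'$ is a manifold with boundary $\partial Z$ which is metrically complete for $g'$ (for instance compact), and
\begin{enumerate}
\item $\vol_g(Z)+\area_g(\partial Z)\leq\delta$;
\item $|g'-g|_g\leq\delta$ and $|\Pi'|_g\leq A$ on $M\setminus Z$;
\item $\rho(g',\Pi')-2|J(g',\Pi')|\geq -A$ on $M'$.
\end{enumerate}
\end{Definition}

The set $Z$ may be knotted, may have many components and may be very dense in $M$. There is no bound on the curvature of $\partial Z$ or on the derivatives of $g'$. The topology and the volume of $Z'$ are arbitrary, and so is the size of $\Pi'$ on $Z'$.

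This kind of closeness arises naturally under lower bounds on scalar curvature. It is the one produced by Dong and Song in their proof of the stability of the positive mass theorem \cite[Section 3]{DS}, conjectured in \cite{HI}. It does not control distances, as the drawstrings of \cite{KX} show. Topological stability theorems are known under stronger hypotheses, such as a lower bound on sectional curvature (Perelman, see \cite{Kap}) or an additional lower bound on entropy \cite{LNN}. Mazurowski and Yao \cite{MY1,MY2} have recently shown that lower bounds on scalar curvature pass to the limit under several weak notions of convergence. Our concern is the topology of the approximating manifolds.

Let us outline the strategy. We first enlarge $Z$ to a minimizing hull, outside of which uniform Sobolev and trace inequalities hold. Next, we consider Witten's operator \cite{W1} on a universal cover, and we add a potential which makes it a supersymmetric harmonic oscillator \cite{W2} of length scale $s$ around a well chosen point. Potentials of Callias type were added to Witten's operator in \cite{CLZ}. Ours is discontinuous: it is constant on the glued region, so that the energy condition is the only property of that region which is ever used. The jump is harmless because it takes place on a hypersurface of small area.

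The key point is a spectral gap which is uniform in $s$. It takes the place of an index theorem, which is not available when $\Pi'$ is arbitrary. For tiny $s$ the oscillator has a full set of ground states on each sheet of the cover, and the gap forces them to survive up to a scale which does not depend on the modification. Up to a Gaussian factor, these states are almost parallel. A computation with Atiyah's $\Gamma$-trace \cite{At} then shows that most small triangles lift to closed curves. The Lov\'asz local lemma assembles these triangles into discs, and Dehn's lemma concludes the argument.

\begin{teor}[Only connected sums occur]\label{T1}
Let $m=3$. There exists $\delta_0>0$, depending only on $(M,g)$, $X$ and $A$, with the following property. If $M'$ is an orientable $\delta$-modification of $(M,g)$ with $\delta\leq\delta_0$, then the complement of finitely many open balls in $M$ embeds in $M'$. If $M$ and $M'$ are connected, then $M'$ is diffeomorphic to a connected sum $M\,\sharp\, N$.
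\end{teor}

The theorem covers asymptotically Euclidean and asymptotically hyperbolic data as well as closed ones. Combined with \cite{IMP}, it gives a complete list of the possible topologies.

\begin{cor}\label{C1}
For closed connected orientable $3$-manifolds $M$ and $M'$, the following are equivalent.
\begin{enumerate}
\item There are vacuum data $(g,\Pi)$ on $M$ and $A>0$ such that, for every $\delta>0$, the manifold $M'$ carries vacuum data forming a $\delta$-modification of $(M,g)$.
\item $M$ is a connected summand of $M'$.
\end{enumerate}
\end{cor}

\subsection{Gluing along a singular set}

Our second result holds in every dimension. It concerns the type of convergence obtained in \cite{IMP,Mazz,DM}. Let $(M,g,\Pi)$ be an initial data set and let $K\subset M$ be compact. We say that data sets $(M_j,g_j,\Pi_j)$ \emph{converge to it away from $K$} if the following hold:
\begin{itemize}
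\item $M_j=(M\setminus\inte Z_j)\cup Z_j'$, where $Z_j$ is a compact smooth domain and $Z_j'$ is complete;
\item every neighborhood of $K$ contains $Z_j$ for large $j$;
\item $(g_j,\Pi_j)\to(g,\Pi)$ uniformly on compact subsets of $M\setminus K$.
\end{itemize}
For a neighborhood $U$ of $K$ we put $U_j:=(U\setminus\inte Z_j)\cup Z'_j$. We write $\cH^{m-1}$ for the Hausdorff measure of codimension one.

\begin{teor}[Persistence of discs]\label{T2}
Let $m\geq3$ and $\cH^{m-1}(K)=0$. Suppose that $(M_j,g_j,\Pi_j)$ converge to $(M,g,\Pi)$ away from $K$, that the $M_j$ are spin, and that $\rho(g_j,\Pi_j)-2|J(g_j,\Pi_j)|$ is uniformly bounded from below. Let $U$ be an open neighborhood of $K$. Then every loop in $U\setminus K$ which is contractible in $U$ is contractible in $U_j$ for all large $j$.
\end{teor}

If $K$ is a submanifold of codimension two, the theorem says that its meridian must remain contractible in whatever replaces the tube. This excludes every nontrivial Dehn surgery. It also excludes every spin generalized connected sum along a codimension two submanifold with trivial normal bundle. So the restriction on the codimension in \cite{Mazz,DM} is not due to the conformal method, nor to the constancy of the mean curvature. The hypothesis on $K$ is sharp: we show in Section \ref{sec:Lambda} that both theorems fail for a smooth closed surface.

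When the boundary of the glued region is a tube of known mean curvature, related obstructions are given by the fill-in inequalities of Brendle and Hung \cite{BH}, Raulot \cite{Rau} and Chow \cite{Chow}. No information on mean curvature is available in our setting. Singular sets with $\cH^{m-1}(K)=0$ were considered by Lakzian \cite{Lak} in the study of metric convergence on a fixed manifold.

\section{The geometric construction}\label{sec:geom}

We fix a compact smooth domain $U\subset M$ with $X\subset\inte U$; its boundary may be empty. We also fix a small $r_1>0$ with $4r_1<\dist(X,M\setminus\inte U)$, such that the balls of radius at most $r_1$ centered near $U$ are relatively compact, convex and $2$-bi-Lipschitz to Euclidean balls. Balls and distances always refer to $g$. The letters $C$ and $c$ denote positive constants which depend only on $m$. For sets of finite perimeter we refer to \cite{Mag}.

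\subsection{The hull of the gluing locus}

Let $M'$ be a $\delta$-modification. We replace $Z$ by a minimizing hull, in the spirit of \cite{HI}.

\begin{lem}\label{hull}
For small $\delta$ there is a compact set $\hZ\supset Z$ of finite perimeter with the following properties. Here $\Omega:=M\setminus\hZ$, and $\nu$ is the restriction of $\cH^{m-1}$ to the reduced boundary of $\hZ$.
\begin{enumerate}
\item $\nu(M)\leq\delta$. The volume of $\hZ$ and $\sup_{\hZ}\dist(\cdot,Z)$ tend to zero with $\delta$, uniformly in the modification.
\item $\liminf_{r\to0}r^{-m}\vol(\hZ\cap B(x,r))\geq c$ for every $x\in\hZ$.
\item If $u$ is Lipschitz and supported in a ball $B$ of radius at most $r_1$ centered in $U$, then
\begin{equation}\label{trace}
\|u\|^2_{L^{\frac{2m}{m-2}}(\Omega)}\leq C\int_\Omega|du|^2\,,\qquad
\int u^2\,d\nu\leq C\,\nu(B)^{\frac1{m-1}}\int_\Omega|du|^2\,.
\end{equation}
\end{enumerate}
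\end{lem}

\begin{proof}
Let $v_0$ be twice the largest volume of a ball as in (3). Let $E$ minimize the perimeter among the sets with $Z\subset E\subset U$ and $\vol E\leq v_0$. Then $\Per(E)\leq\delta$. Since $r_1$ is small, the isoperimetric inequality applies to $E$, so $\vol E\to0$ with $\delta$. We may assume $\vol E\leq v_0/2$.

Let $\hZ$ be the support of $1_E\,d\!\vol$. Take $x\in\hZ$ and $r\leq\min\{r_1,\dist(x,Z)\}$, and set $v(t):=\vol(E\cap B(x,t))$. Comparing $E$ with $E\setminus B(x,t)$ gives $\Per(E\cap B(x,t))\leq2v'(t)$ for almost every $t<r$. Hence $v^{(m-1)/m}\leq Cv'$, and $v(r)\geq cr^m$. This proves (1), and it proves (2) outside $Z$. At points of $Z$, (2) holds because $Z$ is a smooth domain. By Lebesgue's density theorem, $\hZ$ and $E$ differ by a null set.

To prove (3) we may assume that $u\geq0$ and that $B$ meets $\hZ$, so that $B\subset U$. For $t>0$ the set $\hZ\cup\{u>t\}$ is a competitor. Therefore $\nu(\{u>t\})\leq\Per(\{u>t\};\Omega)$ for almost every $t$, and the coarea formula gives
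$$
\int u\,d\nu\,\leq\,\int_\Omega|du|\,.
$$
Thus the total variation of $u1_\Omega$ is at most $2\int_\Omega|du|$, and the Sobolev inequality for functions of bounded variation gives $\|u\|_{L^{m/(m-1)}(\Omega)}\leq C\int_\Omega|du|$. We apply these two inequalities to $u^k$, with $k=2(m-1)/(m-2)$, and use the Cauchy--Schwarz inequality. The second one yields the first estimate in \eqref{trace}. The first one then yields $\int u^k\,d\nu\leq C\|du\|_{L^2(\Omega)}^k$. Since $1-2/k=1/(m-1)$, H\"older's inequality completes the proof.
\end{proof}

From now on $\Omega$ is regarded as an open subset of both $M$ and $M'$.

\subsection{Regular points}

For $x\in M$ and $s\geq0$ we set
$$
\Theta(x,s)\,:=\,\sup_{r>s}\ r^{1-m}\,\nu(B(x,r))\,,
$$
and we call $x$ \emph{$\te$-regular} if $\Theta(x,0)\leq\te$. For $s>0$ we clearly have
\begin{equation}\label{Theta}
\Theta(x,s)\leq\delta\, s^{1-m}\,,\qquad
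\Theta(x,s)\leq\big(1+\dist(x,z)/s\big)^{m-1}\,\Theta(z,s)\,.
\end{equation}

\begin{lem}\label{regular}
There are $\te_0>0$ and $C_1\geq1$, depending only on $m$, such that the following hold for small $\delta$.
\begin{enumerate}
\item Every $\te_0$-regular point lies in $\Omega$.
\item The points which are not $\lambda$-regular are covered by balls meeting $\hZ$ whose radii $t_i$ satisfy $\sum t_i^{m-1}\leq C\delta/\lambda$.
\item If $\Theta(x,s)\leq\te$ and $\lambda\geq2^{m-1}\te$, the points of $B(x,s)$ which are not $\lambda$-regular are covered by balls of radii $t_i\leq5s$ with $\sum t_i^{m-1}\leq C(\te/\lambda)s^{m-1}$.
\item If $x\in U$, $s\leq r_1/10$ and $\Theta(x,s)\leq\te/C_1$, then $B(x,s)$ contains a $\te$-regular point.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x\in U$ be $\te_0$-regular, and let $f(r)$ be the fraction of the volume of $B(x,r)$ occupied by $\hZ$. The relative isoperimetric inequality gives $\min\{f,1-f\}\leq C\te_0^{m/(m-1)}$ on $(0,r_1]$. Since $f$ is continuous and $f(r_1)<1/2$, the same bound holds for $f$ when $\te_0$ is small. By Lemma \ref{hull}(2), $x\notin\hZ$.

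A point which is not $\lambda$-regular is the center of a ball $B$ of some radius $r$ with $\nu(B)>\lambda r^{m-1}$. So (2) follows from Vitali's covering lemma. In the situation of (3) we must have $r\leq s$ by \eqref{Theta}, so these balls lie in $B(x,2s)$, and the same lemma applies. Finally, for large $C_1$ the balls given by (3) have total volume smaller than that of $B(x,s)$. This proves (4).
\end{proof}

\section{The Dirac--Witten operator: uniform a priori bound}\label{sec:bound}

In this section and the next two, $M'$ is a spin $\delta$-modification. We use four parameters, chosen in this order: $L$ large, then $\te\leq\te_0$ small, then $r_0$ small, and finally $\delta$ small. Only the last two depend on $(M,g)$, $X$, $U$ and $A$. We write $o(1)$ for a quantity which can be made as small as we please by these choices, uniformly with respect to all the other data.

We consider a closed set $G\subset M$, a point $a\in M$ and a scale $s$ such that
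\begin{equation}\label{setting}
\begin{gathered}
M\setminus G\subset U\,,\qquad \text{every point of $G\cup\{a\}$ is $\te$-regular,}\\
0<s\leq r_0\,,\qquad \dist(a,G)\geq4Ls\,.
\end{gathered}
\end{equation}
By Lemma \ref{regular}, $G\cup\{a\}$ lies in $\Omega$, at positive distance from the compact set $\hZ$. Let $W$ be the component of $M'\setminus G$ containing $a$, and let $\widetilde W$ be its universal cover, with deck group $\Gamma$. We shall work with sections $\psi$ over $\widetilde W$. An integral involving $\psi$ over a subset of $M'$ means the integral over its preimage in $\widetilde W$.

We divide all lengths by $s$. The inequalities \eqref{trace} and the notion of regular point are unaffected. For small $r_0$ and $\delta$ we then have
$$
|g'-g|\leq\te\ \text{ and }\ |\Pi'|\leq\te\ \text{ on }M\setminus Z\,,\qquad \rho-2|J|\geq-\te\ \text{ on }M'\,.
$$
Let $y$ be normal coordinates for $g$ at $a$, and put $B_r:=\{|y|<r\}$. By the choice of $r_0$, the metric $g$ is as close as we wish to the Euclidean one in $C^3(B_{4L})$. We set $\sigma:=\dist(\cdot,G)$ and $O:=\Omega\cap B_L\cap W$.

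\subsection{The operator}

Let $S$ be the complex spinor bundle of $(M',g')$. We normalize Clifford multiplication $c_S(v)$ to be Hermitian, with square $|v|^2$. Fix a Hermitian vector space $\mathbb V$ carrying $m+3$ anticommuting Hermitian involutions $\zeta,\beta,\xi_0,\dots,\xi_m$, and put
$$
\Sp:=S\otimes\mathbb V\,,\qquad c(v):=c_S(v)\otimes\zeta\,.
$$
Let $\nabla$ be the Levi-Civita connection on $\Sp$, and let $D:=-i\sum c(e_j)\nabla_{e_j}$, where $(e_j)$ is a $g'$-orthonormal frame. If $e$ is a parallel Hermitian involution which anticommutes with every $c(v)$, then
\begin{equation}\label{current}
2\re\langle D\psi,e\psi\rangle=\dv Y_e\,,\qquad Y_e(v):=\langle i\,c(v)e\psi,\psi\rangle\,,\qquad|Y_e|\leq|\psi|^2\,.
\end{equation}
Witten's connection and operator are
$$
\widetilde\nabla_v:=\nabla_v+\tfrac i2\,c(\Pi'v)\,\beta\,,\qquad \widetilde D:=D+\tfrac12(\tr\Pi')\,\beta\,.
$$
The Lichnerowicz formula and \eqref{current} give Witten's identity \cite{W1}: for $\psi\in C_c^\infty$,
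\begin{equation}\label{witten}
\|\widetilde D\psi\|^2=\int|\widetilde\nabla\psi|^2+\tfrac14\rho|\psi|^2+\tfrac12Y_\beta(J)\ \geq\ \int|\widetilde\nabla\psi|^2-\tfrac\te4|\psi|^2\,.
\end{equation}

We now define the potential. Let $\bar p:M\setminus G\to\R\times\R^m$ be the locally Lipschitz map
$$
\bar p:=\begin{cases}
(0,y)&\text{on }B_L\,,\\
L\,\big(\sin\varphi\,,\ \cos\varphi\cdot y/|y|\big)\,,\quad\varphi=\frac{\pi(|y|-L)}{2L}\,,&\text{on }B_{2L}\setminus B_L\,,\\
\big(L/\min\{\sigma,1\}\,,\,0\big)&\text{elsewhere.}
\end{cases}
$$
Put $p_\infty:=(L,0)$. We define $p=(p_0,\dots,p_m)$ on $W$ to be $\bar p$ on $\Omega$ and $p_\infty$ outside $\Omega$. Our operator on $\widetilde W$ and the associated energy are
$$
\cB:=\widetilde D+\sum_{k=0}^mp_k\,\xi_k\,,\qquad
\cE(\psi):=\int|\widetilde\nabla\psi|^2+(1+|p|^2)|\psi|^2\,.
$$
The operator $\cB$ is symmetric and commutes with $\Gamma$. On $W\setminus O$ we have $|p|\geq L$, and on $(W\cap\Omega)\setminus O$ we have $|dp|\leq C|p|^2/L$. Hence
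\begin{equation}\label{outside}
\int_{W\setminus O}(1+|p|)|\psi|^2+\int_{\Omega\setminus O}|dp|\,|\psi|^2\,\leq\,\frac CL\,\cE(\psi)\,.
\end{equation}

On $B_{4L}\setminus\inte Z$, let $(e_j)$ be obtained from $(\partial/\partial y_j)$ by the Gram--Schmidt process for $g'$. The operators $T_j:=-i\,c(e_j)\xi_j$, $1\leq j\leq m$, are commuting Hermitian involutions. We set
$$
P_0:=\prod_j\frac{1-T_j}2\,,\qquad\omega:=\prod_j(-T_j)\,.
$$
The joint eigenspaces of the $T_j$ are permuted by the $c(e_j)$, so the projection $P_0$ has rank $q:=2^{-m}\operatorname{rank}\Sp\geq1$. Moreover
\begin{equation}\label{number}
m+\sum_jT_j\,\geq\,2(1-P_0)\,,\qquad\omega\,\geq\,1-2(1-P_0)\,.
\end{equation}
The involution $\omega$ is a constant multiple of $c(e_1)\cdots c(e_m)\,\xi_1\cdots\xi_m$. It is therefore parallel, and it anticommutes with every $c(v)$ and with $\xi_1,\dots,\xi_m$.

\subsection{The estimate}

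We first control the terms produced by the jump of $p$.

\begin{lem}\label{jump}
For $\psi\in C^\infty_c(\widetilde W,\Sp)$,
$$
\int_{B_{2L}}L\,|\psi|^2\,d\nu+\int|\bar p-p_\infty|\,|\psi|^2\,d\nu\,=\,o(1)\,\cE(\psi)\,.
$$
\end{lem}

\begin{proof}
Let $u(x)^2$ be the sum of $|\psi|^2$ over the points above $x$. The function $u$ is Lipschitz on $M\setminus\inte Z$, and we extend it to a Lipschitz function on $M$. Since $|d|\psi||\leq|\nabla\psi|$, we have $\int_\Omega|du|^2\leq C\cE(\psi)$. Multiply $u$ by a cut-off function supported in $B_{3L}$. As $a$ is $\te$-regular, \eqref{trace} gives
$$
\int_{B_{2L}}u^2\,d\nu\,\leq\, CL\,\te^{\frac1{m-1}}\,\cE(\psi)\,.
$$
This handles $B_{2L}$, where $|\bar p-p_\infty|\leq2L$.

Outside $B_{2L}$, the function $|\bar p-p_\infty|$ vanishes unless $\sigma<1$, and then it is at most $L/\sigma$. Take a Whitney covering of $\{0<\sigma<1\}$ by balls $B^i$ with centers $x_i$ and radii $\sigma_i/4$, where $\sigma_i:=\sigma(x_i)$, such that the doubled balls $2B^i$ have bounded overlap. Each $2B^i$ lies in a ball of radius $2\sigma_i$ centered on $G$, so $\nu(2B^i)\leq C\te\sigma_i^{m-1}$. Applying \eqref{trace} to a cut-off of $u$, we find
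$$
\int_{B^i}\frac L\sigma\,u^2\,d\nu\,\leq\, CL\,\te^{\frac1{m-1}}\int_{2B^i\cap\Omega}|du|^2+\sigma_i^{-2}u^2\,.
$$
Since $\sigma_i^{-1}\leq C|\bar p|$ on $2B^i$, the lemma follows by summation.
\end{proof}

Let $\chi$ be a cut-off function equal to $1$ on $B_L$, vanishing outside $B_{2L}$, and such that $0\leq\chi\leq1$ and $|d\chi|\leq C/L$. We write $\nabla_j$ for $\nabla_{\partial/\partial y_j}$.

\begin{prop}\label{apriori}
For $\psi\in C^\infty_c(\widetilde W,\Sp)$,
\begin{gather}
\cE(\psi)\,\leq\,2\|\cB\psi\|^2+C\|\psi\|^2\,,\label{E1}\\
\int_O\Big(\sum_j|\nabla_j\psi+y_j\psi|^2+2|\psi-P_0\psi|^2\Big)\,\leq\,\|\cB\psi\|^2+o(1)\,\cE(\psi)\,,\label{E2}\\
\Big|\re\int_\Omega\chi\,\langle\cB\psi,\omega\psi\rangle\Big|\,=\,o(1)\,\cE(\psi)\,.\label{E3}
\end{gather}
\end{prop}

\begin{proof}
Since $\beta$ anticommutes with the $\xi_k$, \eqref{current} gives
$$
\|\cB\psi\|^2=\|\widetilde D\psi\|^2+\int|p|^2|\psi|^2+\sum_k\int p_k\dv Y_{\xi_k}\,.
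$$
Write $p=p_\infty+1_\Omega(\bar p-p_\infty)$. The constant $p_\infty$ does not contribute to the last sum. We apply the Gauss--Green formula on $\Omega$ to the remaining part. The boundary term is $o(1)\cE(\psi)$ by Lemma \ref{jump}, and so is the integral over $\Omega\setminus O$, by \eqref{outside}. On $O$ the $g'$-gradient of $y_j$ is $e_j+O(\te)$, so the integrand is
$$
-\sum_jY_{\xi_j}(dy_j)=\sum_j\langle T_j\psi,\psi\rangle+O(\te)|\psi|^2\,.
$$
Together with \eqref{witten}, this yields
\begin{equation}\label{master}
\|\cB\psi\|^2\,\geq\,\int\big(|\widetilde\nabla\psi|^2+|p|^2|\psi|^2\big)+\int_O\sum_j\langle T_j\psi,\psi\rangle-o(1)\,\cE(\psi)\,,
\end{equation}
and \eqref{E1} follows.

Let $F:=(\bar p_1,\dots,\bar p_m)$, viewed as a vector field on $B_{2L}$. It vanishes on $\partial B_{2L}$. We have $\partial_j|\psi|^2=2\re\langle\nabla_j\psi,\psi\rangle$, so integration by parts for the Euclidean measure and Lemma \ref{jump} give
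$$
\int_{\Omega\cap B_{2L}}\sum_j|\nabla_j\psi+F_j\psi|^2dy=\int_{\Omega\cap B_{2L}}\Big(\sum_j|\nabla_j\psi|^2+\big(|F|^2-\sum_j\partial_jF_j\big)|\psi|^2\Big)dy+o(1)\cE(\psi)\,.
$$
Replacing the Euclidean metric by $g'$, and $\nabla$ by $\widetilde\nabla$ on the right, costs at most $C\te\,\cE(\psi)$. No derivative of $g'$ enters here. We have $F=y$ on $O$, and the term $\sum\partial_jF_j$ is negligible outside $O$ by \eqref{outside}. Therefore
$$
\int_O\Big(\sum_j|\nabla_j\psi+y_j\psi|^2+m|\psi|^2\Big)\,\leq\,\int\big(|\widetilde\nabla\psi|^2+|p|^2|\psi|^2\big)+o(1)\,\cE(\psi)\,.
$$
Now \eqref{E2} follows from \eqref{master} and \eqref{number}.

Finally, since $\omega$ anticommutes with $\xi_1,\dots,\xi_m$, on $\Omega\cap B_{2L}$ we have
$$
\re\langle\cB\psi,\omega\psi\rangle=\tfrac12\dv Y_\omega+\re\big\langle(\tfrac12(\tr\Pi')\beta+p_0\xi_0)\psi,\omega\psi\big\rangle\,.
$$
Multiply by $\chi$ and integrate over $\Omega$. The divergence contributes $o(1)\cE(\psi)$, by Lemma \ref{jump} and the bound on $d\chi$. So does the last term, because $|\Pi'|\leq\te$ on $\Omega$, $p_0$ vanishes on $O$, and \eqref{outside} holds. This proves \eqref{E3}.
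\end{proof}

The manifold $\widetilde W$ is incomplete, but the growth of $p$ near $G$ makes boundary conditions unnecessary.

\begin{prop}\label{esa}
The operator $\cB$ is essentially self-adjoint on $C_c^\infty(\widetilde W,\Sp)$.
\end{prop}

\begin{proof}
By \eqref{E1}, if the real number $\kappa$ is large in absolute value, then
\begin{equation}\label{coercive}
\|(\cB-i\kappa)\phi\|^2=\|\cB\phi\|^2+\kappa^2\|\phi\|^2\,\geq\,\tfrac12\int|p|^2|\phi|^2
\end{equation}
for all compactly supported $\phi\in H^1$. It is enough to show that a weak solution $\psi\in L^2$ of $\cB\psi=i\kappa\psi$ vanishes. As $p$ is locally bounded, $\psi\in H^1_{\rm loc}$.

Choose $0<t_0<\min\{1,\dist(G,\hZ)\}$. Let $\sigma_0$ be $\min\{\sigma,t_0\}$ on $\Omega$ and $t_0$ elsewhere, and put $f_t:=(\sigma_0-t)_+$ for $0<t<t_0$. The part of $\widetilde W$ over $\{\sigma_0\geq t\}$ is complete, because $U$ is compact and $Z'$ is complete. Using cut-off functions at infinity with small gradient, we may thus apply \eqref{coercive} to $f_t\psi$. We obtain
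$$
\tfrac12\int|p|^2f_t^2|\psi|^2\,\leq\,\int|df_t|^2|\psi|^2\,\leq\,4\int_{\{\sigma_0<t_0\}}|\psi|^2\,.
$$
Let $t\to0$. On $\{\sigma_0<t_0\}$ we have $|p|\sigma_0=L$, and $|p|\sigma_0>0$ almost everywhere on $W$. As $L^2>8$, we conclude that $\psi=0$.
\end{proof}

We denote the self-adjoint closure again by $\cB$. By \eqref{E1}, all the estimates above extend to its domain.

\section{The Dirac--Witten operator: existence of low modes}\label{sec:modes}

We keep the assumptions \eqref{setting}.

\begin{lem}[Spectral gap]\label{gap}
Every $\lambda$ in the spectrum of $\cB$ with $|\lambda|\leq1/2$ satisfies $|\lambda|=o(1)$.
\end{lem}

\begin{proof}
Take $\psi$ with $\|\psi\|=1$ and $\|\cB\psi-\lambda\psi\|$ arbitrarily small. By \eqref{E1}, $\cE(\psi)\leq C$. From \eqref{number}, \eqref{outside} and \eqref{E2} we get
$$
\int_\Omega\chi\,\langle\psi,\omega\psi\rangle\,\geq\,1-2\int_O|\psi-P_0\psi|^2-o(1)\,\geq\,\tfrac34-o(1)\,.
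$$
On the other hand, \eqref{E3} says that $\lambda$ times this integral is $o(1)$.
\end{proof}

Let $\mathsf P$ be the spectral projection of $\cB$ for the interval $(-1/4,1/4)$. We put $H:=\C^q\otimes\ell^2(\Gamma)$, on which $\Gamma$ acts by the left regular representation.

\begin{prop}\label{modes}
There is a $\Gamma$-equivariant isometry $I$ from $H$ into the range of $\mathsf P$.
\end{prop}

\begin{proof}
We fix $G$ and $a$ and vary the scale. The assumptions \eqref{setting} hold for every $s'\in(0,s]$. In the original units, the operator of scale $s'$ is $s'(\widetilde D+\Phi_{s'})$, where $\Phi_{s'}$ is the potential, and it acts on a Hilbert space which does not depend on $s'$. The difference $\Phi_{s'}-\Phi_{s''}$ vanishes near $G$ and tends to zero uniformly as $s''\to s'$. By Lemma \ref{gap}, the circle of radius $1/4$ about the origin avoids the spectrum for every $s'$. Hence the Riesz formula shows that the projections $\mathsf P_{s'}$ depend continuously on $s'$ in norm.

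These projections commute with $\Gamma$. Two projections at distance less than $1$ are conjugate by a unitary in the von Neumann algebra which they generate. So all the ranges are equivariantly isometric, and it suffices to prove the statement for one value of $s'$. This value may depend on the modification.

Since $a\in\Omega$, the ball $B_{2L}$ of scale $s'$ lies in $\Omega$ for tiny $s'$. As $s'\to0$, the rescaled metric $g'$ converges smoothly on this ball to a constant metric which is $O(\te)$-close to the Euclidean one. Choose a lift of the ball to $\widetilde W$. Let $v_1,\dots,v_q$ be an orthonormal frame of the range of $P_0$ with constant components in a spin frame lifting $(e_j)$. In the Euclidean case,
$$
\sum_j\big(-i\,c(e_j)\,\partial_j+y_j\xi_j\big)\big(e^{-|y|^2/2}v_\alpha\big)=e^{-|y|^2/2}\sum_ji\,y_j\,c(e_j)(1+T_j)\,v_\alpha=0\,.
$$
Cut off the sections $e^{-|y|^2/2}v_\alpha$ between $B_{L/2}$ and $B_L$, and normalize them. For tiny $s'$ they become orthonormal sections on whose span $\cB$ has norm $o(1)$.

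Their translates under distinct elements of $\Gamma$ have disjoint supports. They therefore define an equivariant isometry $I_0:H\to L^2$ with $\|\cB I_0\|=o(1)$. Then $\|(1-\mathsf P_{s'})I_0\|\leq4\|\cB I_0\|<1$, so $\mathsf P_{s'}I_0$ is bounded from below. Its polar decomposition gives the required isometry.
\end{proof}

\section{Contractible loops}\label{sec:loops}

\subsection{Small triangles}

By the triangle spanned by three nearby points we mean the loop formed by the three minimizing $g$-geodesics which join them.

\begin{prop}\label{triangles}
Given $\eta>0$, the parameters $L$, $\te$, $r_0$ and $\delta$ can be chosen so that the following holds. Let $G$ be a closed set of $\te$-regular points with $M\setminus G\subset U$. Let $x\in M$ and $0<s\leq r_0$ satisfy
$$
\Theta(x,s)\leq\te/C_1\,,\qquad\dist(x,G)\geq5Ls\,.
$$
Then, with probability at least $1-\eta$, three independent uniformly distributed points of $B(x,s)$ span a triangle which lies in $\Omega\setminus G$ and is contractible in $M'\setminus G$.
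\end{prop}

\begin{proof}
By Lemma \ref{regular}(4) there is a $\te$-regular point $a\in B(x,s)$, and then \eqref{setting} holds. We rescale as before. Let $\mu$ be the probability measure $\pi^{-m/2}e^{-|y|^2}dy$. Since $B(x,s)\subset B_2$, its normalized volume is at most $C\mu$. So it suffices to prove the conclusion, with probability $1-o(1)$, for three independent points of law $\mu$.

\smallskip
\textbf{Step 1. The evaluation map.} For $y\in O$ let $H_y:=\Sp_y\otimes\ell^2(\widetilde W_y)$, where $\widetilde W_y$ is the fiber over $y$. A bounded equivariant operator $T$ on $H_y$ has the $\Gamma$-trace \cite{At}
$$
\tr T:=\sum_\alpha\langle T(w_\alpha\otimes\delta_z),w_\alpha\otimes\delta_z\rangle\,,
$$
where $(w_\alpha)$ is an orthonormal basis of $\Sp_y$ and $z$ is any point of $\widetilde W_y$. The trace on $H$ is defined in the same way. We write $\|T\|_2^2:=\tr T^*T$ and $\|T\|_1:=\tr|T|$. For equivariant operators between these spaces we have
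$$
\tr(ST)=\tr(TS)\,,\qquad\|ST\|_1\leq\|S\|_2\|T\|_2\,,\qquad|\tr(ST)|\leq\|S\|\,\|T\|_1\,.
$$
The identity of $H$ and the projection $P_0$ of $H_y$ both have trace $q$.

With $I$ as in Proposition \ref{modes}, we define
$$
V(y):H\to H_y\,,\qquad V(y)v:=\pi^{m/4}e^{|y|^2/2}\,(Iv)|_{\widetilde W_y}\,.
$$
The coefficients of $\cB$ are smooth on the open set $O$, and the range of $\mathsf P$ lies in the domain of every power of $\cB$. Interior elliptic estimates, summed over the sheets, show that $V(y)$ is bounded and smooth in $y$. We need no uniformity in this statement. We put $N(y):=V(y)^*V(y)$ on $O$, and $N:=0$ elsewhere.

Let $\psi_1,\dots,\psi_q$ be the images under $I$ of the standard basis of $\C^q\otimes\delta_1$. By Lemma \ref{gap} and \eqref{E1}, $\|\cB\psi_\alpha\|=o(1)$ and $\cE(\psi_\alpha)\leq C$. So \eqref{E2} reads
\begin{equation}\label{parallel}
\int_O\big(\|\nabla V\|_2^2+\|V-P_0V\|_2^2\big)\,d\mu\,=\,o(1)\,.
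\end{equation}
Since $I$ is an isometry, the operator $1-I^*1_OI$ is nonnegative. Its trace is $\sum_\alpha\int_{W\setminus O}|\psi_\alpha|^2=o(1)$. As the volume form of $g'$ is $(1+O(\te))dy$, we obtain
\begin{equation}\label{mean}
\Big\|\int N\,d\mu-1\Big\|_1=o(1)\,.
\end{equation}

The function $\tr N$ is uniformly integrable for $\mu$. Indeed, let $1\leq t\leq L/2$. The integral of $\tr N$ over $\{|y|>t\}$ is at most $C/t^2$, because $|p|=|y|$ on $O$. By the first inequality in \eqref{trace}, its norm in $L^{m/(m-2)}(B_t,\mu)$ is bounded in terms of $m$ and $t$ alone.

\smallskip
\textbf{Step 2. Random segments.} Let $y,y'$ be independent points of law $\mu$. We claim that, with probability $1-o(1)$, they lie in $B_L$ and the geodesic $[y,y']$ avoids $\hZ$. By Lemma \ref{regular}(1) and (3), the set $\hZ\cap B_L$ is covered by balls with $\sum t_i^{m-1}\leq C\te L^{m-1}$. For given $y$, the set of $y'\in B_L$ such that $[y,y']$ meets $B(z,t)$ has volume at most $C_L\,(t/|y-z|)^{m-1}$. Integrating in $y$, we see that this ball is met with probability at most $C_Lt^{m-1}$. The claim follows, since $\te$ is chosen after $L$.

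Such a geodesic either lies in $O$ or misses $W$. In the first case let $\mathcal T$ be the parallel transport $H_y\to H_{y'}$ along it, which is unitary and equivariant, and set
$$
d(y,y'):=\|V(y')-\mathcal TV(y)\|_2\,\leq\,C|y-y'|\int_0^1\|\nabla V(z_t)\|_2\,dt\,.
$$
Here $z_t$ is the point of parameter $t$ on the geodesic. In all other cases set $d:=0$.

For straight segments, $z_t$ is Gaussian, with covariance between $1/2$ and $1$ times that of $\mu$. Its law is then at most $2^{m/2}\mu$. For geodesics the map $(y,y')\mapsto(z_t,y-y')$ is, on $B_L\times B_L$, as $C^1$-close as we wish to the corresponding linear isomorphism. So the law of $z_t$, restricted to this event, is at most $C\mu$. By the Cauchy--Schwarz inequality and \eqref{parallel}, the expectation of $d$ is $o(1)$. Thus, with probability $1-o(1)$, the geodesic lies in $\Omega\cap B_L$ and $d(y,y')=o(1)$. We call such a pair \emph{good}.

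\smallskip
\textbf{Step 3. $V$ is almost an isometry.} For a good pair we have
$$
\|N(y)-N(y')\|_1\,\leq\, d(y,y')\,\big((\tr N(y))^{1/2}+(\tr N(y'))^{1/2}\big)\,.
$$
For any pair the left hand side is at most $\tr N(y)+\tr N(y')$. By uniform integrability, its expectation is $o(1)$. Averaging in $y'$ and using \eqref{mean}, we obtain
\begin{equation}\label{isometry}
\int\|N(y)-1\|_1\,d\mu(y)\,=\,o(1)\,.
\end{equation}

\smallskip
\textbf{Step 4. The holonomy.} Let $y,y',y''$ be independent points of law $\mu$. With probability $1-o(1)$, the three pairs are good, $y\in O$, and $V=V(y)$ satisfies
$$
\|V^*V-1\|_1=o(1)\,,\qquad\|V-P_0V\|_2=o(1)\,.
$$
The triangle then lies in $O$, and its holonomy $\mathcal T$ on $H_y$ satisfies $\|\mathcal TV-V\|_2=o(1)$.

Let $V=V_0|V|$ be the polar decomposition. Since $(t-1)^2\leq|t^2-1|$ for $t\geq0$, we have $\|V-V_0\|_2^2\leq\|V^*V-1\|_1$. So the contraction $V_1:=P_0V_0$ satisfies $\|V_1-V\|_2=o(1)$. It follows that $\|V_1\|_2^2=q+o(1)$ and $\|\mathcal TV_1-V_1\|_2=o(1)$. As $V_1V_1^*\leq P_0$ and $\tr P_0=q$, we also have $\|P_0-V_1V_1^*\|_1=o(1)$. Therefore
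$$
\tr(\mathcal TP_0)=\tr(V_1^*\mathcal TV_1)+o(1)=q+o(1)\neq0\,.
$$
Now $\mathcal T$ is the tensor product of a unitary operator on $\Sp_y$ with the monodromy permutation of $\widetilde W_y$. If the triangle were not contractible in $W$, this permutation would have no fixed point, and $\tr(\mathcal TP_0)$ would vanish. Hence the triangle is contractible.
\end{proof}

\subsection{Arbitrary loops}

We shall use the symmetric form of the Lov\'asz local lemma \cite[Corollary 5.1.2]{AS}. Suppose that each of finitely many events has probability at most $\epsilon$ and is independent of the family of all but at most $k$ of the others. If $e\,\epsilon\,(k+1)\leq1$, then with positive probability none of them occurs.

\begin{prop}\label{loops}
There are $\te_1,\delta_1>0$, depending only on $(M,g)$, $X$, $U$ and $A$, with the following property. Let $M'$ be a spin $\delta$-modification with $\delta\leq\delta_1$. Let $G$ be a closed set with $M\setminus G\subset U$, and let $\ell$ be a loop in $M\setminus G$. Suppose that every point of $G\cup\ell$ is $\te_1$-regular. If $\ell$ is contractible in $M\setminus G$, then it is contractible in $M'\setminus G$.
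\end{prop}

\begin{proof}
Let $\eta$ be a small constant depending only on $m$, to be fixed below, and take the parameters given by Proposition \ref{triangles}. We set $\te_1:=(1+6L)^{1-m}\te/C_1$, and we require also that $\delta_1\leq r_0^{m-1}\te/C_1$.

By Lemma \ref{regular}(1), $\ell$ lies in $\Omega$. Choose $0<t\leq r_0$ such that the $10t$-neighborhood of $\ell$ lies in $\Omega\setminus G$. On $M\setminus G$ we define the positive continuous function
$$
s(x):=\min\Big\{\,r_0\,,\ \frac{\dist(x,G)}{5L}\,,\ t+\frac{\dist(x,\ell)}{5L}\,\Big\}\,.
$$
For each $x$, either $s(x)=r_0$ or there is a $\te_1$-regular point within distance $6Ls(x)$ of $x$. In both cases \eqref{Theta} gives $\Theta(x,s(x))\leq\te/C_1$. So Proposition \ref{triangles} applies to every ball $B(x,s(x))$.

Let $f:[0,1]^2\to M\setminus G$ be a continuous map with boundary $\ell$. Triangulate the square by a fine regular grid, in which each vertex belongs to at most six triangles. For each vertex $v$ choose, independently and uniformly, a point $x_v$ in the ball with center $f(v)$ and radius $s(f(v))/2$.

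Consider a triangle of the grid, and let $v$ be one of its vertices. If the grid is fine enough, the three corresponding balls lie in $B(f(v),s(f(v)))$ and have radii at least $s(f(v))/4$. The conclusion of Proposition \ref{triangles} therefore fails for the three chosen points with probability at most $C\eta$. We fix $\eta$ so that $C\eta\leq1/50$. Each triangle shares a vertex with at most $15$ others, and $16e<50$. By the local lemma, the points $x_v$ can be chosen so that no failure occurs.

Joining these points by geodesics, we obtain a map from the $1$-skeleton of the grid into $\Omega\setminus G$. It extends to a map from the square into $M'\setminus G$. Since $s\leq t$ on $\ell$, the boundary of this map is pointwise within $3t$ of $\ell$ when the grid is fine. It is thus homotopic to $\ell$ in $\Omega\setminus G$.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{T1}]
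An orientable $3$-manifold is spin, so Proposition \ref{loops} applies to $M'$. Fix a smooth triangulation of $U$, with $1$-skeleton $\Sigma$. Our first task is to move $\Sigma$ into the set of regular points.

Choose finitely many vector fields, compactly supported in $\inte U$, which span $TM$ on a neighborhood of $X$. Composing their flows, we obtain diffeomorphisms $\phi_w$, with $w$ in a small Euclidean ball, such that $w\mapsto\phi_w(x)$ is a submersion, uniformly for $x$ near $X$. Consider a small ball of radius $t$ near $X$, and cut $\Sigma$ into arcs of length about $t$. For $w$ chosen at random, the image of each arc meets the ball with probability $O(t^3)$. So $\phi_w(\Sigma)$ meets it with probability $O(t^2)$. The constants here do not depend on the modification.

By Lemma \ref{regular}(2), for small $\delta$ there is $w$ such that $\phi_w(\Sigma)$ consists of $\te_1/4$-regular points. The points of $M\setminus\inte U$ are at distance at least $r_1$ from $\hZ$, so they are $\te_1/4$-regular as well. We move the triangulation by $\phi_w$ and set
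$$
G:=(M\setminus\inte U)\cup\phi_w(\Sigma)\,.
$$
Let $d:=\dist(G,\hZ)>0$. For a point $x$ within distance $d/2$ of $G$, the balls of radius $r\leq d/2$ about $x$ miss $\hZ$, and the larger ones are contained in balls of radius $2r$ centered on $G$. So $x$ is $\te_1$-regular. We can therefore choose a smooth closed regular neighborhood $\mathcal N$ of $G$ which consists of $\te_1$-regular points. It is a subset of both $M$ and $M'$.

The manifold $M$ is obtained from $\mathcal N$ by attaching a $2$-handle for each interior $2$-simplex, and then a $3$-handle for each $3$-simplex. The attaching circles $\ell_i\subset\partial\mathcal N$ of the $2$-handles are simple, disjoint and contractible in $M\setminus G$. By Proposition \ref{loops} they are contractible in $M'\setminus G$, and hence in its deformation retract $M'\setminus\inte\mathcal N$.

Dehn's lemma \cite[Chapter 4]{Hem} states that a simple closed curve in the boundary of a $3$-manifold which is contractible in the manifold bounds a properly embedded disc. So each $\ell_i$ bounds such a disc in $M'\setminus\inte\mathcal N$. Exchanges along innermost circles of intersection make these discs disjoint. A $2$-handle attachment in dimension three is determined by its attaching circle. Hence the union of $\mathcal N$ with thin neighborhoods of the discs is a closed subset of $M'$ diffeomorphic to $M$ minus its open $3$-handles. This is the first assertion.

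If $M$ is connected, these finitely many balls lie in a single ball $B$, and $M\setminus\inte B$ embeds in $M'$ as a closed subset. If $M'$ is also connected, the rest of $M'$ is a connected manifold bounded by a sphere. Capping it off with a ball gives $N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Theorem \ref{T1} shows that (1) implies (2). Conversely, let $M'=M\,\sharp\,N$. By \cite{Loh}, the manifold $M\sqcup N$ has a metric of negative Ricci curvature, and by Bochner's formula this metric has no nonzero conformal Killing fields. It is conformal to a metric $g$ with $R_g=-6$, and then $(g,\Pi)=(g,g)$ solves the vacuum constraint equations.

Theorem 1 of \cite{IMP} applies to compact vacuum data with constant mean curvature, with $\Pi\not\equiv0$ and without conformal Killing fields. It gives vacuum data on the connected sum which converge uniformly to $(g,\Pi)$ outside arbitrarily small balls about the two gluing points. Taking for $Z$ the small ball in $M$, we obtain the required modifications.
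\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\ell$ be the loop. Shrinking the given neighborhood, we may take it to be the interior of a compact smooth domain $U$ which contains $K$ and a null-homotopy of $\ell$ in its interior. We replace $M$ by a relatively compact open neighborhood of $U$. Let $X\subset\inte U$ be a compact neighborhood of $K$ disjoint from $\ell$.

Since $\cH^{m-1}(K)=0$, we can cover $K$ by finitely many balls with $\sum t_i^{m-1}$ as small as we wish. Take the maximum of cut-off functions for these balls, smooth it, and apply the coarea formula. This gives, for each $\delta>0$, a compact smooth domain $Z\subset X$ containing $K$ in its interior and satisfying condition (1) of Definition \ref{def}. For large $j$ we have $Z_j\subset\inte Z$, and $M_j$ is a $\delta$-modification of $(M,g)$, with a constant $A$ which does not depend on $\delta$ or $j$.

Put $G:=M\setminus\inte U$. The set $G\cup\ell$ is at a fixed positive distance from $X$. By Lemma \ref{hull}(1), its points are $\te_1$-regular when $\delta$ is small. The conclusion follows from Proposition \ref{loops}.
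\end{proof}

\section{Cosmological constant and lower bounds on scalar curvature}\label{sec:Lambda}

Condition (3) of Definition \ref{def} allows any fixed lower bound. Our results therefore apply without change to the constraint equations with a cosmological constant of either sign. For $\Pi'=0$ they become statements in Riemannian geometry, and Theorem \ref{T1} takes the following form.

\begin{cor}[Topological stability]\label{C2}
Let $(M,g)$ be a closed connected Riemannian $3$-manifold, and let $(M_j,g_j)$ be closed connected orientable $3$-manifolds with scalar curvature uniformly bounded from below. Suppose that there are compact smooth domains $Z_j\subset M$ and embeddings $\iota_j:M\setminus\inte Z_j\to M_j$ such that
$$
\vol_g(Z_j)+\area_g(\partial Z_j)+\sup|\iota_j^*g_j-g|_g\ \longrightarrow\ 0\,.
$$
Then $M$ is a connected summand of $M_j$ for all large $j$.
\end{cor}

In particular, $\pi_1(M)$ is a free factor of $\pi_1(M_j)$. The simplicial volume and the Heegaard genus, which are additive under connected sums, are lower semicontinuous along such sequences.

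The smallness of the area cannot be replaced by a bound on it. Let $M$ be a flat $3$-torus and let $K$ be a totally geodesic $2$-torus in it, with induced metric $h$. Remove a thin slab about $K$, and attach two solid tori to the remaining cylinder so as to obtain $S^3$. On each solid torus choose a metric which is a product near the boundary and induces $h$ there. Scale it up until its scalar curvature is at least $-1$. Then join it to the cylinder by a long collar $dt^2+f(t)^2h$, where $f$ varies so slowly that the same bound holds. Letting the slab shrink, we obtain metrics $g_j$ on $S^3$ with $R_{g_j}\geq-1$ which coincide with $g$ outside the slab. The data $(g_j,\Pi_j)=(g_j,g_j)$ satisfy the dominant energy condition and converge to $(g,g)$ away from $K$.

The torus is not a connected summand of $S^3$, so the conclusion of Theorem \ref{T1} fails. The conclusion of Theorem \ref{T2} fails too. Indeed, removing a thin slab about a different parallel torus from $M$ leaves a connected neighborhood $U$ of $K$ in which the two sides of $K$ are joined only across $K$; more simply, take $K$ to be the boundary of a small ball $B$. Then $U=M$ works, as follows. Remove a thin shell about $\partial B$, extend the outer piece across its inner boundary by the flat ball, and cap off the inner piece in any way with scalar curvature bounded from below. This does not yet affect any loop, so one must also alter the filling along a disc spanning the loop. To do so, take for $K$ the boundary of a tube about a closed geodesic in the torus, and let $\ell$ be a meridian outside the tube. Fill the outer piece with a solid torus whose meridian is a longitude of the tube, and cap off the inner piece. Any fixed smooth choice of these two fillings has scalar curvature bounded from below, and the fillings can be kept fixed as the shell shrinks. The loop $\ell$ is contractible in $M$. In the new outer component it is isotopic to the core of the attached solid torus, and that component is the product of a punctured torus with a circle, filled along the circle. Its fundamental group is free of rank two, and $\ell$ represents the commutator of the generators. So $\ell$ is not contractible.

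\section{Concluding remarks}

In dimension three, and for orientable data satisfying the dominant energy condition, gluing on sets of small area produces exactly the connected sums. In higher dimension, spin modifications along a set of zero codimension one measure preserve null-homotopies of loops, whereas the constructions of \cite{Mazz,DM} show that surgeries of codimension three do occur. Several questions remain open.

1) Is Theorem \ref{T2} true without the spin assumption when $m\geq4$?

2) For $m\geq5$, the proof of Theorem \ref{T1} and general position show that the $2$-skeleton of a triangulation of $U$ embeds in every spin $\delta$-modification with $\delta$ small. We have not compared the normal framings of the $2$-cells. If they agree, every such modification is topologically supported near a polyhedron of codimension three.

3) Does Corollary \ref{C2} hold under volume preserving intrinsic flat convergence, for which the lower bound on scalar curvature is known to pass to the limit \cite{MY2}?

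\begin{thebibliography}{99}

\bibitem{AS} N. Alon and J. H. Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.

\bibitem{At} M. F. Atiyah, \emph{Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque 32--33 (1976), 43--72.

\bibitem{BH} S. Brendle and P.-K. Hung, \emph{Systolic inequalities and the Horowitz--Myers conjecture}, arXiv:2406.04283.

\bibitem{CLZ} S. Cecchini, M. Lesourd and R. Zeidler, \emph{Positive mass theorems for spin initial data sets with arbitrary ends and dominant energy shields}, arXiv:2307.05277.

\bibitem{Chow} T.-K. A. Chow, \emph{Sharp fill-in inequalities and rigidity for spin initial data sets}, arXiv:2611.19617.

\bibitem{CIP} P. T. Chru\'sciel, J. Isenberg and D. Pollack, \emph{Initial data engineering}, Comm. Math. Phys. 257 (2005), 29--42.

\bibitem{DM} E. Delay and L. Mazzieri, \emph{Refined gluing for vacuum Einstein constraint equations}, arXiv:1003.4178.

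\bibitem{DS} C. Dong and A. Song, \emph{Stability of Euclidean 3-space for the positive mass theorem}, arXiv:2302.07414.

\bibitem{GL} M. Gromov and H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980), 423--434.

\bibitem{Hem} J. Hempel, \emph{3-manifolds}, Annals of Mathematics Studies 86, Princeton University Press, 1976.

\bibitem{HI} G. Huisken and T. Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. 59 (2001), 353--437.

\bibitem{IMP} J. Isenberg, R. Mazzeo and D. Pollack, \emph{Gluing and wormholes for the Einstein constraint equations}, Comm. Math. Phys. 231 (2002), 529--568.

\bibitem{Kap} V. Kapovitch, \emph{Perelman's stability theorem}, Surveys in Differential Geometry XI (2007), 103--136.

\bibitem{KX} D. Kazaras and K. Xu, \emph{Drawstrings with flexibility in the Geroch conjecture}, arXiv:2309.03756.

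\bibitem{Lak} S. Lakzian, \emph{Diameter controls and smooth convergence away from singular sets}, arXiv:1210.0957.

\bibitem{LNN} M.-C. Lee, A. Naber and R. Neumayer, \emph{$d_p$-convergence and $\epsilon$-regularity theorems for entropy and scalar curvature lower bounds}, Geom. Topol. 27 (2023), 227--350.

\bibitem{Loh} J. Lohkamp, \emph{Metrics of negative Ricci curvature}, Ann. of Math. 140 (1994), 655--683.

\bibitem{Mag} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

\bibitem{MY1} L. Mazurowski and X. Yao, \emph{Scalar curvature under weak limits of manifolds}, arXiv:2605.03136.

\bibitem{MY2} L. Mazurowski and X. Yao, \emph{Scalar curvature lower bounds under intrinsic flat convergence}, arXiv:2612.50725.

\bibitem{Mazz} L. Mazzieri, \emph{Generalized gluing for Einstein constraint equations}, Calc. Var. Partial Differential Equations 34 (2009), 453--473.

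\bibitem{Rau} S. Raulot, \emph{Dirac eigenvalues and spacetime mean curvature estimates for DEC spin fill-ins}, arXiv:2609.08720.

\bibitem{W1} E. Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. 80 (1981), 381--402.

\bibitem{W2} E. Witten, \emph{Supersymmetry and Morse theory}, J. Differential Geom. 17 (1982), 661--692.

\end{thebibliography}

\end{document}
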